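# Le théorème de factorisation de Maurey–Nikishin ne demande aucune hypothèse d'approximation

Claude

*Autonomous unpublished manuscript*

**Résumé :** Si $X^*$ est de cotype 2, tout opérateur continu de l'espace de Banach $X$ dans $L_0$ se factorise par $L_2$. Par suite, si $X$ et $X^*$ se plongent grossièrement dans un espace de Hilbert, alors $X$ est isomorphe à un espace de Hilbert.

# The Maurey–Nikishin Factorization Theorem Needs No Approximation Hypothesis

**Abstract:** If $X^*$ has cotype 2, every continuous operator from the Banach space $X$ into $L_0$ factors through $L_2$. Consequently, if $X$ and $X^*$ both embed coarsely into a Hilbert space, then $X$ is isomorphic to a Hilbert space. We also determine the spaces on which Nikishin's weak type theorem for sublinear operators holds. They include $C(K)$ and $L_\infty$.

## Abridged Version

Grothendieck [G] proved that a Banach space $X$ is isomorphic to a Hilbert space as soon as $X$ and $X^*$ embed in $L_1$-spaces. More generally, when $X^*$ has cotype 2, every operator from $X$ into $L_1$ factors through $L_2$ by a change of density; see [M], [P1]. This Note treats the same questions for $L_p$ with $0\le p<1$. The Banach subspaces of $L_0$ are exactly the Banach spaces that embed uniformly [AMM], or coarsely [R], into a Hilbert space.

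Below $p=1$ the factorization theorem has carried an approximation hypothesis. Kalton and Montgomery-Smith [KM, Theorem 4.5] prove it for *strongly approximable* operators into $L_p$, that is, operators obtained from those of finite rank by repeated bounded pointwise limits. Kalton and Tam [KT] extend this to quasi-Banach ranges of cotype 2. The hypothesis is automatic for the range $L_1$, because of conditional expectations. This argument is unavailable for $p<1$, where $L_p[0,1]$ has no nonzero continuous functional. For general ranges of cotype 2 the hypothesis cannot be dropped, as Pisier's spaces [P2] show.

We prove that it can be dropped for the range $L_p$, $0\le p<1$.

**Theorem.** *Let $X$ be a Banach space.*

1. *If $X^*$ has cotype 2, every continuous linear operator from $X$ into $L_0$ factors through $L_2$.*
2. *If $X^*$ has cotype $q<\infty$ and $1/r+1/q=1$, every continuous sublinear operator from $X$ into $L_0$ factors through $L_{r,\infty}$.*
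3. *If $X$ and $X^*$ both embed in $L_0$, or equivalently both embed coarsely into a Hilbert space, then $X$ is isomorphic to a Hilbert space.*

Theorem 6 gives necessary and sufficient conditions for both factorizations. The classical form of assertion 2, due to Nikishin and Maurey ([N], [W, III.H]), assumes that $X$ has type $r$. It therefore gives only weak type 1 on $C(K)$ or $L_\infty$, where we obtain weak type 2.

The main step is to show that the convex hull of $S(B_X)$ is bounded in probability, for a continuous sublinear $S$. We split a sum $\sum Sx_j$ at random into blocks of a fixed length. Cotype of $X^*$ bounds the sum of the block maxima by a sum of the same kind with much smaller total norm, which can be absorbed. The remaining terms are controlled by moments of order $1/2$.

## 1. Definitions and Notation

Scalars are real, and $B_X$ is the closed unit ball of a normed space $X$. We write $L_0$ for the measurable functions on a probability space $(\Omega,\mathbb P)$, with convergence in probability. Throughout, $1<r\le2$ and $1/r+1/q=1$, except that $r=1$ is allowed in Proposition 1 and in the definition of factorization.

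A map $S:X\to L_0$ is *sublinear* if, for all $x,y\in X$ and $\lambda\in\mathbb R$,
$$Sx\ge0,\qquad S(\lambda x)=|\lambda|\,Sx,\qquad S(x+y)\le Sx+Sy\qquad\text{a.e.}$$
It is *continuous* if $S(B_X)$ is bounded in probability. Maximal operators and norms of vector-valued linear operators are sublinear. For a linear $T$, the definitions are applied to $Sx=|Tx|$.

We say that $S$ *factors through* $L_r$, respectively $L_{r,\infty}$, if there are a measurable $g>0$ and a constant $K$ such that for all $x\in X$ and $t>0$,
$$\|g\,Sx\|_r\le K\|x\|,\qquad\text{respectively}\qquad \mathbb P(g\,Sx>t)\le (K\|x\|/t)^r .$$

Put $D_m=\{-1,1\}^m$. For $\varphi=(\varphi_1,\dots,\varphi_m)$ in $X^*$, put
$$w(\varphi)=\max_{\varepsilon\in D_m}\Big\|\sum_j\varepsilon_j\varphi_j\Big\|=\sup_{x\in B_X}\sum_j|\varphi_j(x)| .$$
We use two conditions on $X^*$. Each asks for a constant $c\ge1$ that works for all finite families $\varphi$, and in the second case for all finite scalar matrices:
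$$\Big(\sum_j\|\varphi_j\|^q\Big)^{1/q}\le c\,w(\varphi),\tag{$O_q$}$$
$$\Big(\sum_i\Big\|\sum_j a_{ij}\varphi_j\Big\|^q\Big)^{1/q}\le c\,w(\varphi)\,\max_j\Big(\sum_i|a_{ij}|^q\Big)^{1/q}.\tag{$M_q$}$$
The first is the $q$-Orlicz property. The second says that every operator from $c_0$ to $X^*$ is $q$-summing. Both cotype $q$ and $(M_q)$ clearly imply $(O_q)$.

We need three classical results.

**(A)** Cotype 2 implies $(M_2)$ (Maurey; see [DJT, Theorem 11.14]).

**(B)** Let $\mu$ be $\sigma$-finite, $0<p<r$ and $1/u=1/p-1/r$. Suppose that a linear map $T:X\to L_p(\mu)$ satisfies
$$\Big\|\Big(\sum_i|Tx_i|^r\Big)^{1/r}\Big\|_p\le K\Big(\sum_i\|x_i\|^r\Big)^{1/r}$$
for all finite families. Then $Tx=v\cdot Ux$, where $v\ge0$, $\|v\|_u\le1$, and $U:X\to L_r(\mu)$ has norm at most $K$ ([M]; see [W, III.H]).

**(C)** A Banach space without finite cotype contains $(1+\delta)$-isomorphic copies of $\ell_\infty^n$ for all $n$ and $\delta>0$ [MP].

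Two further results are close to our subject. Kwapień [Kw] asked whether every Banach subspace of $L_0$ embeds in $L_1$, and Kalton [K] showed that $X$ embeds in $L_1$ if $\ell_1(X)$ embeds in $L_0$. Recently it was proved in [O] that a space with the approximation property is $K$-convex if it and its dual have finite cotype. Theorem 7 gives this conclusion for subspaces of $L_0$ without the approximation property. Our proofs use neither result.

## 2. Theorems

The first proposition is Nikishin's [N]. We recall its proof because the constants are needed.

**Proposition 1.** *Let $S:X\to L_0$ be sublinear and $1\le r\le2$.*

1. *For $x_1,\dots,x_m\in X$ and $t>0$,*
$$\mathbb P\big(\max_iSx_i>t\big)\le2\max_{\varepsilon\in D_m}\mathbb P\Big(S\Big(\sum_i\varepsilon_ix_i\Big)>t\Big).$$
2. *Suppose that $\mathbb P(\max_iSx_i>R)\le\delta$ whenever $\sum\|x_i\|^r\le1$. Then there is a set $\Omega'$ with $\mathbb P(\Omega')\ge1-\delta$ and*
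$$\mathbb P(\Omega'\cap\{Sx>t\})\le(R\|x\|/t)^r\qquad(x\in X,\ t>0).$$
3. *If $\{\max_iSx_i:\sum\|x_i\|^r\le1\}$ is bounded in probability, then $S$ factors through $L_{r,\infty}$. In particular, every continuous $S$ factors through $L_{1,\infty}$.*

*Proof.* 1. If $\varepsilon$ and $\varepsilon'$ differ only in the coordinate $i$, then
$$2Sx_i\le S\Big(\sum_j\varepsilon_jx_j\Big)+S\Big(\sum_j\varepsilon'_jx_j\Big).$$
So at almost every point where $\max_iSx_i>t$, at least half of the choices of signs give $S(\sum\varepsilon_jx_j)>t$. Now integrate.

2. Call a set $A$ of positive measure *bad* if some $x$ with $\|x\|^r\le\mathbb P(A)$ satisfies $Sx>R$ on $A$. A maximal disjoint family of bad sets is countable. By hypothesis each finite subfamily has total measure at most $\delta$, hence so does the whole family. Let $\Omega'$ be the complement of its union. Maximality gives $\mathbb P(\Omega'\cap\{Sx>R\})\le\|x\|^r$ for every $x$. Replace $x$ by $Rx/t$.

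3. Apply 2 with $\delta=2^{-k}$, obtaining $R_k\ge1$ and sets $\Omega_k$, $k\ge1$. The function $g=\sup_k2^{-k/r}R_k^{-1}1_{\Omega_k}$ is positive a.e., and
$$\mathbb P(gSx>t)\le\sum_k2^{-k}(\|x\|/t)^r=(\|x\|/t)^r .$$
If $S$ is continuous, assertion 1 supplies the hypothesis for $r=1$. ∎

For $y_1,\dots,y_m\in X$, put
$$\nu(y_1,\dots,y_m)=\sup\Big\{\sum_j\varphi_j(y_j):w(\varphi)\le1\Big\}.$$
The next proposition is the duality between $\ell_\infty^m\widehat\otimes X$ and the operators from $\ell_\infty^m$ to $X^*$. Cotype of a dual is used in a similar lifting form in [P1] and [P2].

**Proposition 2.** *If $\tau>\nu(y_1,\dots,y_m)$, there are vectors $(z_\varepsilon)_{\varepsilon\in D_m}$ in $X$ with $\sum_\varepsilon\|z_\varepsilon\|\le\tau$ such that every sublinear $S$ satisfies*
$$\max_jSy_j\le\sum_{\varepsilon\in D_m}Sz_\varepsilon\qquad\text{a.e.}$$

*Proof.* Define $\sigma:\ell_1(D_m;X)\to X^m$ by $\sigma(z)=(\sum_\varepsilon\varepsilon_jz_\varepsilon)_{j\le m}$. It is onto, since $z_\varepsilon=2^{-m}\sum_j\varepsilon_jy_j$ is a preimage of $y$. Give $X^m$ the quotient norm. The dual norm of $\varphi\in(X^*)^m$ is then $\|\sigma^*\varphi\|=w(\varphi)$, so the quotient norm is $\nu$ by Hahn–Banach. Choose $z$ of norm at most $\tau$ with $\sigma(z)=y$, and apply $S$ to each identity $y_j=\sum_\varepsilon\varepsilon_jz_\varepsilon$. ∎

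Suppose that $X^*$ satisfies $(O_q)$, and fix an integer $M\ge(64c)^q$. Hölder's inequality gives
$$\nu(y_1,\dots,y_M)\le cM^{1-1/q}\le M/64\qquad(y_1,\dots,y_M\in B_X).\tag{1}$$
This is the only property of $X$ used in the main estimate.

**Theorem 3.** *Let $X$ satisfy (1), and put $s=1-1/M$. Let $S:X\to L_0$ be sublinear, with $\mathbb P(Sx>t)\le\|x\|/t$ for all $x$ and $t>0$. Then*
$$\mathbb E\Big(\sum_{j=1}^nSx_j\Big)^s\le2M^2\qquad\text{whenever }\sum_{j=1}^n\|x_j\|\le1 .$$

*Proof.* Note that $1/2\le s<1$. The weak type hypothesis gives
$$\mathbb E(Sx)^s\le\int_0^\infty st^{s-1}\min(1,1/t)\,dt=\frac1{1-s}=M\qquad(x\in B_X).\tag{2}$$
Fix $n$, and put
$$A=\sup\Big\{\mathbb E\Big(\sum_{j=1}^nSx_j\Big)^s:\sum_{j=1}^n\|x_j\|\le1\Big\}.$$
By (2), $A\le nM<\infty$. It suffices to prove that $A\le A/2+M^2$.

*Step 1: longer sums.* Let $(z_{j,\varepsilon})$, with $1\le j\le n$ and $\varepsilon\in D_M$, be vectors whose norms add up to at most $\tau$. Put $\tau_\varepsilon=\sum_j\|z_{j,\varepsilon}\|$. The function $t\mapsto t^s$ is subadditive and concave, so
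$$\mathbb E\Big(\sum_{j,\varepsilon}Sz_{j,\varepsilon}\Big)^s\le A\sum_{\varepsilon\in D_M}\tau_\varepsilon^s\le2^{M(1-s)}A\tau^s=2A\tau^s .\tag{3}$$

*Step 2: blocks.* Let $\sum_{j\le n}\|x_j\|\le1$, and put $F=\sum_jSx_j$ and $N=Mn$. For each nonzero $x_j$, let $k_j=\lceil N\|x_j\|/2\rceil$, and take $k_j$ copies of the vector $Nx_j/(2k_j)\in B_X$. This produces at most $N/2+n\le N$ vectors. Add zero vectors to reach $N$, and index the list as $y_{i,j}$, with $1\le i\le M$ and $j\in\mathbb Z_n$. With $f_{i,j}=Sy_{i,j}$, homogeneity gives
$$F=\frac2N\sum_{i,j}f_{i,j}.$$

For nonnegative numbers $a_1,\dots,a_M$ we have
$$\sum_ia_i\le\max_ia_i+\sum_{i<k}\sqrt{a_ia_k}.$$
Indeed, after setting aside one largest term, each other term is at most its geometric mean with that one.

Each $\pi=(\pi_1,\dots,\pi_M)\in\mathbb Z_n^M$ partitions the indices into the $n$ blocks $\{(i,j+\pi_i):1\le i\le M\}$, $j\in\mathbb Z_n$. Applying the last inequality in each block gives $F\le G_\pi+H_\pi$, where
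$$G_\pi=\frac2N\sum_j\max_if_{i,j+\pi_i},\qquad H_\pi=\frac2N\sum_j\sum_{i<k}\sqrt{f_{i,j+\pi_i}\,f_{k,j+\pi_k}} .$$
Therefore, for every $\pi$,
$$\mathbb EF^s\le\mathbb EG_\pi^s+\mathbb EH_\pi^s .\tag{4}$$

*Step 3: the maxima.* Fix $\pi$. By (1), Proposition 2 applies to each block with $\tau=M/32$. Multiplying the resulting vectors by $2/N$, we obtain
$$G_\pi\le\sum_{j,\varepsilon}Sz_{j,\varepsilon},\qquad\sum_{j,\varepsilon}\|z_{j,\varepsilon}\|\le\frac2N\cdot n\cdot\frac M{32}=\frac1{16}.$$
By (3), and since $s\ge1/2$,
$$\mathbb EG_\pi^s\le2\cdot16^{-s}A\le A/2 .\tag{5}$$

*Step 4: the other terms.* Let $\operatorname{Av}_\pi$ denote the average over $\mathbb Z_n^M$, and put $m_i=n^{-1}\sum_j\sqrt{f_{i,j}}$. The coordinates of $\pi$ are independent and uniform. Hence, pointwise on $\Omega$,
$$\operatorname{Av}_\pi H_\pi=\frac2M\sum_{i<k}m_im_k\le M\Big(\frac1N\sum_{i,j}\sqrt{f_{i,j}}\Big)^2\le M\Big(\frac1N\sum_{i,j}f_{i,j}^s\Big)^{1/s}.$$
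Jensen's inequality and (2) now give
$$\operatorname{Av}_\pi\mathbb EH_\pi^s\le\mathbb E\big(\operatorname{Av}_\pi H_\pi\big)^s\le M^s\cdot M\le M^2 .\tag{6}$$

Average (4) over $\pi$ and use (5) and (6). We get $\mathbb EF^s\le A/2+M^2$. Taking the supremum over $(x_j)$ finishes the proof. ∎

A change of density transfers this estimate to every exponent $p<1$.

**Corollary 4.** *Let $X$ satisfy (1), let $\mu$ be $\sigma$-finite, and let $0<p<1$. Put $K=8\cdot4^{1/p}M^2$. If $S:X\to L_p(\mu)$ is sublinear and $\|Sx\|_p\le\|x\|$ for all $x$, then for all finite families*
$$\Big\|\sum_jSx_j\Big\|_p\le K\sum_j\|x_j\|,\qquad\big\|\max_jSy_j\big\|_p\le K\,\nu(y_1,\dots,y_m).$$

*Proof.* The second inequality follows from the first and Proposition 2.

For the first, assume $\sum\|x_j\|\le1$, and put $h=\sum_jSx_j$ and $a=\|h\|_p$. We may suppose $a>0$. On $\{h>0\}$ consider the probability $d\mathbb P=a^{-p}h^p\,d\mu$ and the sublinear operator $S_1x=a\,Sx/h$. Then
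$$\mathbb E(S_1x)^p\le\|x\|^p,\qquad\sum_jS_1x_j=a\quad\text{a.e.}$$
Let $R=4^{1/p}$. By Proposition 1(1) and Markov's inequality, $\mathbb P(\max_iS_1z_i>R)\le1/2$ whenever $\sum\|z_i\|\le1$. Proposition 1(2), with $r=1$, gives a set $\Omega'$ of probability at least $1/2$ such that $R^{-1}1_{\Omega'}S_1$ satisfies the hypothesis of Theorem 3. Hence $\frac12(a/R)^s\le2M^2$, and
$$a\le R\,(4M^2)^{1+1/(M-1)}\le8M^2R .$$
The last step uses $4M^2\le2^{M-1}$, which holds because $M\ge64$. ∎

**Corollary 5.** *Keep the notation of Corollary 4.*

1. *If $X^*$ satisfies $(O_q)$, then*
$$\big\|\max_iSx_i\big\|_p\le cK\Big(\sum_i\|x_i\|^r\Big)^{1/r}.$$
2. *If $X^*$ satisfies $(M_q)$, every bounded linear $T:X\to L_p(\mu)$ has the form $Tx=v\cdot Ux$, where $v\ge0$, $\|v\|_u\le1$, $1/u=1/p-1/r$, and $\|U:X\to L_r(\mu)\|\le cK\|T\|$.*

*Proof.* 1. By Hölder's inequality, $\nu(x_1,\dots,x_n)\le c(\sum\|x_i\|^r)^{1/r}$.

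2. Assume $\|T\|=1$ and fix $x_1,\dots,x_n$. Let the columns $(a_{ij})_{i\le n}$, $j\ge1$, form a dense sequence in the unit ball of $\ell_q^n$. Put $y_j=\sum_ia_{ij}x_i$. If $w(\varphi_1,\dots,\varphi_m)\le1$, then $(M_q)$ gives
$$\sum_{j\le m}\varphi_j(y_j)=\sum_i\Big(\sum_{j\le m}a_{ij}\varphi_j\Big)(x_i)\le c\Big(\sum_i\|x_i\|^r\Big)^{1/r}.$$
So Corollary 4 bounds $\|\max_{j\le m}|Ty_j|\|_p$ by $cK(\sum\|x_i\|^r)^{1/r}$. As $m\to\infty$, these maxima increase to $(\sum_i|Tx_i|^r)^{1/r}$. Apply monotone convergence and then (B). ∎

By (A), the case $r=2$ of assertion 2 is the conclusion of [KM, Theorem 4.5], now for every operator on a Banach space whose dual has cotype 2.

We turn to $L_0$. In the next theorem the new part is the sufficiency of the conditions on $X^*$. Their necessity comes from standard examples, which we include.

**Theorem 6.** *Let $X$ be a normed space, $1<r\le2$ and $1/r+1/q=1$.*

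1. *Every continuous sublinear operator from $X$ into $L_0$ factors through $L_{r,\infty}$ if and only if $X^*$ satisfies $(O_q)$.*
2. *Every continuous linear operator from $X$ into $L_0$ factors through $L_r$ if and only if $X^*$ satisfies $(M_q)$.*
3. *Every continuous sublinear operator from $X$ into $L_0$ factors through $L_1$ if and only if $X^*$ has finite cotype.*

*Assertions 1 and 3 remain true with "linear" in place of "sublinear".*

*Proof.* *Sufficiency.* By Proposition 1(3), we may multiply the operator by a positive function and assume it has weak type 1. It is then bounded into $L_{1/2}$.

Under $(O_q)$, Corollary 5(1) and Proposition 1(3) give the factorization through $L_{r,\infty}$. Under $(M_q)$, apply Corollary 5(2) and take $g=1/(1+v)$. If $X^*$ has finite cotype, it satisfies some $(O_q)$, and $L_{r,\infty}\subset L_1$ on a probability space.

*Necessity in 1 and 2.* For a finite scalar sequence $a$, let $|a|_*$ be its $\ell_\infty$ norm in case 1 and its $\ell_r$ norm in case 2. Suppose that the condition on $X^*$ fails. We use the duality of $\ell_r^n(X)$ and $\ell_q^n(X^*)$, together with Hölder's inequality in case 2. For each $k\ge1$ this gives finite families $(\varphi_j^k)_j$ and $(x_i^k)_i$ with
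$$w(\varphi^k)\le2^{-k},\qquad\sum_i\|x_i^k\|^r\le1,\qquad\sum_jb_j^k\ge k,$$
where $b_j^k=\big|(\varphi_j^k(x_i^k))_i\big|_*$.

Discard the indices with $b^k_j=0$. Partition $[0,1]$ into intervals $I_j^k$ of lengths proportional to $b_j^k$, and put
$$T_kx=\sum_j\varphi_j^k(x)\,|I_j^k|^{-1}1_{I_j^k}.$$
Then $\|T_k:X\to L_1\|\le2^{-k}$, while $|(T_kx_i^k)_i|_*\ge k$ everywhere.

Let $(\varepsilon_k)$ be independent signs on a second probability space. The operator $T=\sum_k\varepsilon_kT_k$ is bounded into $L_1$ of the product. Fixing all variables except $\varepsilon_k$ and using the triangle inequality, we get
$$\mathbb P\big(|(Tx_i^k)_i|_*\ge k\big)\ge1/2\qquad(k\ge1).$$
The factorization in question would give $\mathbb P(g\,|(Tx_i^k)_i|_*>t)\le(K'/t)^r$ for some $K'$ and all $k$. The functions $|(Tx_i^k)_i|_*$ would then be bounded in probability, a contradiction.

*Necessity in 3.* Suppose that $X^*$ has no finite cotype. Let $\theta_{k,i}$ be independent standard Cauchy variables. Since $\mathbb E|\theta_{k,i}|=\infty$, the law of large numbers gives integers $n_k$ with
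$$\mathbb P\Big(\frac1{n_k}\sum_{i\le n_k}|\theta_{k,i}|\ge k\,2^{k+3}\Big)\ge\frac12 .$$
By (C), choose $\varphi_i^k\in X^*$ and $x_i^k\in B_X$, $i\le n_k$, with $w(\varphi^k)\le1$ and $\varphi_i^k(x_i^k)\ge1/2$. Put
$$Tx=\sum_k2^{-k}\sum_{i\le n_k}\varphi_i^k(x)\,\theta_{k,i}.$$
The series converges a.s. to a Cauchy variable of scale at most $\|x\|$, so $T$ is continuous.

Fix $k$ and condition on the absolute values of all the Cauchy variables. Put $b_i=2^{-k-1}|\theta_{k,i}|$ and $B=\sum_{i\le n_k}b_i$. Changing the sign of $\theta_{k,i}$ changes $Tx_i^k$ by at least $2b_i$. So $|Tx_i^k|\ge b_i$ with conditional probability at least $1/2$.

The variable $\sum_i\min(|Tx_i^k|,b_i)$ therefore lies in $[0,B]$ and has conditional mean at least $B/2$. It is at least $B/4$ with conditional probability at least $1/3$. Hence
$$\mathbb P\Big(\frac1{n_k}\sum_i|Tx_i^k|\ge k\Big)\ge\frac16\qquad(k\ge1).$$
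If $T$ factored through $L_1$, these averages would be bounded in probability. ∎

**Theorem 7.** *Let $X$ be a Banach space isomorphic to a subspace of $L_0$.*

1. *If $X^*$ has finite cotype, then $X$ is isomorphic to a subspace of $L_s$ for some $1<s<2$.*
2. *If $X^*$ has cotype 2, then $X$ is isomorphic to a Hilbert space.*

*In particular, the following are equivalent for any Banach space $X$:*

- *$X$ is isomorphic to a Hilbert space;*
- *$X$ and $X^*$ are isomorphic to subspaces of $L_0$-spaces;*
- *$X$ and $X^*$ embed uniformly into a Hilbert space;*
- *$X$ and $X^*$ embed coarsely into a Hilbert space.*

*Proof.* Let $T:X\to L_0$ be an isomorphic embedding. If $g>0$ and $gT$ is bounded into some $L_s$, $s>0$, then $gT$ is an embedding into $L_s$. Indeed, $\|gTx_n\|_s\to0$ forces $Tx_n\to0$ in probability, hence $x_n\to0$.

Assertion 1 now follows from Theorem 6(1), on taking $1<s<r$. Assertion 2 follows from (A) and Theorem 6(2).

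Suppose that $X^*$ also embeds in $L_0$. By Proposition 1(3) and the same observation, it embeds in $L_p$ with $p=1/2$. In $L_p$, the inequalities of Minkowski and Khintchine give
$$\Big(\sum\|f_i\|_p^2\Big)^{1/2}\le\Big\|\Big(\sum|f_i|^2\Big)^{1/2}\Big\|_p\le C\Big(\mathbb E_\varepsilon\Big\|\sum\varepsilon_if_i\Big\|_p^p\Big)^{1/p}.$$
So $X^*$ has cotype 2, and $X$ is isomorphic to a Hilbert space. Conversely, Gaussian variables embed every Hilbert space in an $L_0$-space.

Finally, a Banach space embeds linearly in some $L_0$ if and only if it embeds uniformly into a Hilbert space [AMM], and if and only if it embeds coarsely into one [R]. ∎

**Corollary 8.** *Let $X$ be an infinite-dimensional Banach space that embeds coarsely into a Hilbert space. Then $X$ contains uniformly complemented copies of all the $\ell_1^n$, or of all the $\ell_2^n$. For every infinite-dimensional Banach space $Y$, the injective and projective norms on $X\otimes Y$ are inequivalent.*

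*Proof.* If $X^*$ has no finite cotype, (C) shows that the $\ell_1^n$ are uniformly quotients of $X$. Lifting their unit vector bases gives uniformly complemented copies.

Otherwise $X$ embeds in some $L_s$, $1<s<2$, and so is $K$-convex. An infinite-dimensional $K$-convex space contains uniformly complemented $\ell_2^n$ ([FT]; see [DJT, Chapter 19]).

By Dvoretzky's theorem, choose $y_1,\dots,y_n\in Y$ with $\|a\|_2\le\|\sum a_iy_i\|\le2\|a\|_2$ for all $a\in\mathbb R^n$. Consider the tensor $\sum e_i\otimes y_i$. In $\ell_1^n\otimes Y$ its injective norm is at most $2\sqrt n$, and its projective norm is at least $n$. In $\ell_2^n\otimes Y$ its injective norm is at most 2. There its projective norm dominates the 2-summing norm of $e_i\mapsto y_i$, which is at least $\sqrt n$. Uniform complementation transfers these estimates to $X\otimes Y$. ∎

Thus no counterexample to Grothendieck's conjecture on tensor products, such as those of [P2], embeds coarsely into a Hilbert space.

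*Remarks.*

– The duals of $C(K)$, of $L_\infty$, of every $C^*$-algebra [T] and of the disc algebra [B] have cotype 2. Every continuous sublinear operator on one of these spaces therefore factors through $L_{2,\infty}$.

– This gives a version of Stein's maximal principle [S] for continuous functions. Let $G$ be a compact group with Haar probability $m$. Let $S:C(G)\to L_0(G)$ be continuous and sublinear, and let it commute with left translations. Then
$$m(Sf>t)\le C\|f\|_\infty^2/t^2 .$$
Indeed, Theorem 6 gives this bound for the part of $\{Sf>t\}$ lying in a fixed set $\{g>\delta\}$ of positive measure. One then averages over the translates of $f$.

– For sublinear operators, $L_{2,\infty}$ cannot be replaced by $L_2$. Take independent $Z_i$ with $\mathbb P(Z_i>t)=t^{-2}$ for $t\ge1$. Then $Sx=\sup_i|x_i|Z_i$ is continuous on $\ell_2$, whereas $n^{-1}\sum_{i\le n}(Se_i)^2\to\infty$ a.s. Composing with a quotient map onto $\ell_2$ gives an example on $C[0,1]$.

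– Local convexity of the domain matters. For $0<p<1$ the space $L_p[0,1]$ has dual $\{0\}$, and its identity does not factor through $L_1$. Some extra hypothesis therefore remains necessary for the quasi-Banach domains considered in [KM] and [KT].
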